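\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),leftmargin=7ex}
\newcommand{\Z}{\mathbf Z}\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbb T}\newcommand{\cT}{\mathcal T}
\renewcommand{\Pr}{\mathbf P}\newcommand{\Ex}{\mathbf E}
\newcommand{\HH}{\mathbb H}\newcommand{\LL}{\mathbb L}
\newcommand{\cU}{\mathcal U}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\sT}{\mathsf T}\newcommand{\ic}{\mathrm{ic}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\sech}{\operatorname{sech}}

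\title{SPDE Limits of Inhomogeneous ASEP at All Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider ASEP with asymmetry $N^{-1/2}$ on a torus of $N$ sites, where both jump rates across each bond are multiplied by a quenched factor. Corwin and Tsai studied the SPDE limit at half filling, for factors that tend to one. We remove both restrictions. Away from half filling, we prove convergence to the usual KPZ equation whenever an associated ground state is delocalized. This covers i.i.d.\ waiting times with any fixed law of finite variance. For bounded i.i.d.\ disorder of variance $s^2$ we locate the transition exactly: the KPZ limit holds when $|1-2\rho|$ is above $\frac12(s^2\log N)^{1/3}N^{-1/6}$, and tightness fails below this value. Near half filling, we find the limit for all environments whose partial sums are bounded in $L^2$. This result sharpens the theorem of Corwin and Tsai and also corrects it.
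\end{abstract}
\maketitle

\section{Introduction}

This article concerns the Asymmetric Simple Exclusion Process (ASEP) with rates that vary from bond to bond. With constant rates and weak asymmetry, its height function converges to the Kardar--Parisi--Zhang (KPZ) equation \cite{BG}. Corwin and Tsai \cite{CT} introduced a vanishing inhomogeneity with H\"older partial sums into the half-filled system, and found an additional spatial noise in the limit. They left open other densities, and asked whether KPZ behavior survives inhomogeneities in general. Physical arguments \cite{TB,HS,HB} predict that disorder of fixed strength is irrelevant away from half filling and dominant near it. We prove this under weak asymmetry and find the boundary between the two regimes.

The model lives on $\T:=\Z/N\Z$, and we view functions on $\T$ as periodic functions on $\Z$. Fix $a(x)\in(0,\infty)$, $x\in\T$. Subject to exclusion, particles jump from $x$ to $x+1$ at rate $ra(x)$, and from $x+1$ to $x$ at rate $\ell a(x)$, where
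\[
\ell=\tfrac12(1+N^{-1/2}),\qquad r=\tfrac12(1-N^{-1/2}).
\]
There are $n\in(0,N)$ particles, with $n/N\to\rho\in[0,1]$. Let $\sigma(t,x)$ be $1$ at occupied sites and $-1$ at empty ones. The height function satisfies $h(t,x)-h(t,x-1)=\sigma(t,x)$ for $x\in\Z$. A jump from $x+1$ to $x$ raises $h(t,x)$ by $2$, and the reverse jump lowers it by $2$. The initial height is deterministic and real-valued. Set
\[
\gamma:=\tfrac12\log\tfrac\ell r,\quad \kappa:=\sqrt{r\ell},\quad \nu:=1-2\kappa,\quad \theta:=\gamma\big(1-\tfrac{2n}N\big),\quad d_N:=\tfrac{|2n-N|}{\sqrt N},
\]
so that $\gamma\sim N^{-1/2}$ and $N|\theta|\sim d_N$. Our hypotheses are phrased through the \textbf{waiting times} $m(x):=1/a(x)$. We write $m(I):=\sum_{x\in I}m(x)$ for an interval $I$, and $\overline f:=\frac1N\sum_{x\in\T}f(x)$.

The central object is the \textbf{ground state}. By the Perron--Frobenius theorem there are a unique number $J=J(\theta)$ and a unique positive $\psi=\psi_\theta$ with $\psi(0)=1$ and $\psi(x+N)=e^{N\theta}\psi(x)$ such that
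\begin{equation}\label{eq:gs}
\HH\psi(x):=a(x)\big(\kappa\psi(x+1)+\kappa\psi(x-1)-\psi(x)\big)=-J\psi(x).
\end{equation}
Both are smooth in $\theta$. The problems for $\theta$ and $-\theta$ are adjoint with respect to the weights $m$, so $J$ is even. Let $\psi^*$ be the multiple of $\psi_{-\theta}$ for which the periodic function $g:=\psi\psi^*$ has $\overline{mg}=1$. We study the G\"artner transform divided by the ground state,
\begin{equation}\label{eq:U}
U(t,x):=e^{Jt-\gamma h(t,x)}/\psi(x),\qquad x\in\T .
\end{equation}
The relevant coordinate, velocity, diffusivity and noise strength are
\[
\chi:=\partial_\theta\log\psi_\theta,\quad v:=-J'(\theta),\quad D_N:=-J''(\theta),\quad B_N:=\overline{mg^2(1-u^2)},
\]
where $u(x):=\gamma^{-1}\log(\psi(x+1)/\psi(x))$. We will see that $|u|\le1$. Hence a height function can follow $-\gamma^{-1}\log\psi$ within distance $1$, and initial conditions with $U(0,\cdot)\to1$ always exist. We will also see that $\chi$ is increasing, with $\chi(x+N)=\chi(x)+N$. On $\cT:=\R/\Z$, define $\cU_N$ by linear interpolation of
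\[
\cU_N\big(t,\chi(x)/N+Nvt\big):=U(N^2t,x).
\]

\begin{assumption}\label{assu}\leavevmode
\begin{enumerate}
\item There are $c>0$ and integers $K_N=o(\sqrt N)$ such that $c|I|\le m(I)\le|I|/c$ whenever $|I|\ge K_N$.
\item The ground state is \textbf{delocalized}: $\max g/\min g$ is bounded in $N$.
\end{enumerate}
\end{assumption}

Part (a) holds if the rates are bounded above and below. It also follows from
\begin{equation}\label{eq:H}
\max_{|I|\le\sqrt N}\big|m(I)-|I|\big|=o(\sqrt N).
\end{equation}
Below, $\xi$ is spacetime white noise, and $\Rightarrow$ denotes convergence in law for each $T<\infty$ in the Skorokhod space of paths on $[0,T]$, with the uniform norm in space.

\begin{theorem}\label{thm:away}
Let Assumption~\ref{assu}(a) hold.
\begin{enumerate}
\item Suppose that Assumption~\ref{assu}(b) holds and $d_N\to\infty$. Then $D_N$ and $B_N$ are bounded, $\liminf D_N>0$, and $\liminf B_N>0$ if $0<\rho<1$. If $(D_N,B_N)\to(D,B)$ and $\cU_N(0,\cdot)\to\cU^\ic$ in $C(\cT)$, then $\cU_N\Rightarrow\cU$, the mild solution of
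\begin{equation}\label{eq:she}
\partial_t\cU=\tfrac D2\partial_{yy}\cU+\sqrt B\,\xi\,\cU,\qquad \cU(0,\cdot)=\cU^\ic .
\end{equation}
\item Suppose that $0<\rho<1$, $\inf_{N,x}m(x)>0$ and $\overline{g^2}\to\infty$. Then, for all initial conditions, all constants $c_N$ and all $T>0$,
\begin{equation}\label{eq:nottight}
\sup_{t\le TN^2,\,x\in\T}|\log U(t,x)+c_Nt|\longrightarrow\infty\quad\text{in probability.}
\end{equation}
\end{enumerate}
\end{theorem}

In case (a), the rescaled height $\gamma h=Jt-\log\psi-\log U$ is thus the sum of linear growth, a static profile, and a travelling solution of the KPZ equation.

\begin{example}\label{ex}
Theorem~\ref{thm:away}(a) applies to \emph{every} sequence of environments with $c\le m\le1/c$ and $\limsup4\rho(1-\rho)\max m/\overline m<1$. No averaging property is needed, and $m$ may vary on any scale. This is checked in Section~\ref{sect:micro}.
\end{example}

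Next we take $d_N$ bounded. Let $A_N$ be the mean-zero step function on $\cT$ with jump $\frac12(m(x)-\overline m)$ at each point $x/N$, and put
\[
Z_N(t,y):=\exp\big(-\gamma h(N^2t,Ny)+\nu N^2t/\overline m\big),\qquad y\in[0,1],
\]
linearly interpolated in $y$. For a potential $\cV\in H^{-1}(\cT)$ and $\vartheta\in\R$, the limiting equation is
\begin{equation}\label{eq:spde}
\partial_t\cZ=\big(\tfrac12\partial_{yy}+\cV\big)\cZ+\xi\cZ,\qquad \cZ(t,y+1)=e^{\vartheta}\cZ(t,y).
\end{equation}
Its mild solution is recalled in Section~\ref{sect:mp}.

\begin{theorem}\label{thm:half}
Suppose that $N\theta\to\vartheta\in\R$, $\overline m\to1$, $A_N\to A$ weakly in $L^2(\cT)$, and $Z_N(0,\cdot)\to\cZ^\ic$ in $C[0,1]$. If $(A_N-A)^2dy$ converges weakly to a measure $\mu$, which is always true along a subsequence, then $Z_N\Rightarrow\cZ$, the mild solution of \eqref{eq:spde} with initial condition $\cZ^\ic$ and
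\[
\cV=A'+2\mu .
\]
For $\cZ^\ic\not\equiv0$, the process $Z_N$ converges to the solution with potential $A'$ if and only if $A_N\to A$ strongly in $L^2$.
\end{theorem}

\begin{remark}[Comparison with \cite{CT}, and a correction]\label{rmk:CT}
Theorem 1.7 of \cite{CT} takes $n=N/2$, H\"older initial data, and the centering $e^{\nu t}$. With $\mathsf a:=a-1$, it assumes that $-\frac12\sum_{x\le Ny}\mathsf a(x)$ is uniformly H\"older and converges uniformly to some $\mathcal A$. It asserts \eqref{eq:spde} with $\cV=\mathcal A'$.

However, $m-1=-\mathsf a+\mathsf a^2/a$. Suppose that $\frac12\sum_x(\mathsf a^2/a)(x)\delta_{x/N}$ converges to a measure $\mu_0$. Then $A_N$ converges strongly, and Theorem~\ref{thm:half} shows that the potential for the centering $e^{\nu t}$ is $\mathcal A'+\mu_0$. The assertion of \cite{CT} is therefore recovered when $\sum_x\mathsf a(x)^2\to0$, for instance when the H\"older exponent exceeds $\frac12$. In their i.i.d.\ Example 1.3, the constant $\frac12\lim\sum_x\mathsf a(x)^2$ must be added to the potential. For their alternating Example 1.5, where $\mathsf a=\pm N^{-\delta}$, the discrepancy can be seen by hand. There \eqref{eq:gs} is a $2\times2$ problem, which gives
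\[
J=1-\sqrt{1-(1-N^{-2\delta})/N},\qquad N^2(\nu-J)\sim\tfrac12N^{1-2\delta}.
\]
The last quantity is the exponential growth rate of the mean of their process, and it does not vanish for $\delta\le\frac12$.
\end{remark}

Finally, we turn Assumption~\ref{assu}(b) into explicit conditions. We say that the \textbf{homogeneous limit} holds if Theorem~\ref{thm:away}(a) applies and
\[
D_N\to1,\qquad B_N\to4\rho(1-\rho),\qquad 2NJ\to4\rho(1-\rho),\qquad \max_x|\chi(x)-x|=o(N).
\]
In that case $U(N^2t,Ny-vN^2t)$ has the same limit as for constant rates. Statements about random environments are quenched and hold in probability. That is, every subsequence has a further subsequence along which they hold for almost every environment.

\begin{theorem}\label{thm:iid}\leavevmode
\begin{enumerate}
\item If $\rho\ne\frac12$ and \eqref{eq:H} holds, then the homogeneous limit holds. If the $m(x)$ are i.i.d.\ with a fixed law of mean one, and $\rho\in(0,1)\setminus\{\frac12\}$, then the homogeneous limit holds if and only if $t^2\Pr[m(0)>t]\to0$ as $t\to\infty$.
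\item Let $m(x)=1+s_N\zeta(x)$, where the $\zeta(x)$ are i.i.d.\ and bounded with mean zero and variance one, $s_N\ge0$, and $\sup_Ns_N\|\zeta\|_\infty<1$. Put $\Lambda:=Ns_N^2$ and, for $\Lambda>1$,
\[
d_c:=\tfrac12(\Lambda\log\Lambda)^{1/3}.
\]
If $\Lambda$ is bounded and $d_N\to\infty$, or if $\Lambda\to\infty$ and $\liminf d_N/d_c>1$, then the homogeneous limit holds. If $\Lambda\to\infty$ and $\limsup d_N/d_c<1$, then \eqref{eq:nottight} holds.
\end{enumerate}
\end{theorem}

In the remaining regime of (b), both $\Lambda$ and $N\theta$ have finite limits. Theorem~\ref{thm:half} then applies after a Skorokhod coupling, with $\mu=0$ and $A'$ a mean-zero spatial white noise. So the spatial noise of \cite{CT} is seen when $|n-N/2|=O(\sqrt N)$, and disappears beyond this window. For fixed $s_N=s$, the threshold is $|1-2n/N|\sim\frac12(s^2\log N)^{1/3}N^{-1/6}$.

\subsection*{Steps in the proofs}
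We begin with the fact, due to \cite{G} and in the inhomogeneous case to \cite{CT}, that $e^{-\gamma h}$ has linear drift. Dividing by $\psi$ turns this drift into the generator of a nearest-neighbor walk. The proof then has three parts.
\begin{enumerate}[label=\roman*)]
\item A Tanaka-type identity in the coordinate $\chi$ gives all the kernel estimates needed for tightness. It is insensitive to both the drift of the walk and the roughness of its rates.
\item An entropy production bound, in the spirit of \cite{GPV}, identifies the noise. Block estimates were used for this purpose in \cite{DT}. Our bound needs no invariant measure.
\item A Riccati equation for $\psi$ decides whether the ground state is delocalized.
\end{enumerate}
Equation \eqref{eq:gs} is a version of the Hatano--Nelson model \cite{HN}. The link between disordered exclusion and localization was made at the mean-field level in \cite{HS}. The constant in $d_c$ comes from Keller's inequality \cite{K}, as does the leading order of the ground state energy of Hill's operator \cite{McK,DL}. KPZ limits were known for slow bonds of a different type \cite{FGS,Y}. For totally asymmetric jumps, a flux plateau around half filling was established in \cite{BB,S}.

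\subsection*{Further directions}
For general environments, the hypotheses of the two parts of Theorem~\ref{thm:away} leave a gap. We do not treat the critical case $d_N\sim d_c$, and we do not identify the fluctuations in the localized phase. The full line and narrow wedge initial data also remain open.

\subsection*{Outline}
Section~\ref{sect:micro} derives the equation for $U$ and the basic properties of $\psi$. Sections~\ref{sect:walk} and~\ref{sect:tight} contain the kernel estimates and tightness. Theorems~\ref{thm:away} and~\ref{thm:half} are proved in Section~\ref{sect:main}, and Theorem~\ref{thm:iid} in Section~\ref{sect:iid}.

\subsection*{Notation}
Constants $c,C\in(0,\infty)$ do not depend on $N$, and all estimates are for large $N$. We write $\asymp$ for comparison up to such constants, $\nabla f(x):=f(x+1)-f(x)$, $\sT:=TN^2$, and $Q(t,x):=\sigma(t,x)\sigma(t,x+1)$. A star marks a quantity built from $\psi^*$ in place of $\psi$.

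\section{Microscopic Equation for $U(t,x)$}\label{sect:micro}

The drift of $e^{-\gamma h(t,x)}$ is $\HH e^{-\gamma h}(t,x)$. To see this, use $\kappa e^{-\gamma}=r$ and $\kappa e^\gamma=\ell$. At a local minimum of $h$, a local maximum, or any other point, both expressions equal $a(x)e^{-\gamma h(t,x)}$ times $r-\ell$, $\ell-r$, or $0$, respectively. With $w:=\nabla\log\psi=\gamma u$, it follows that
\begin{equation}\label{eq:Lang}
dU=\LL U\,dt+dM,\qquad \LL f(x):=p(x)\nabla f(x)-q(x)\nabla f(x-1),
\end{equation}
where $p(x):=\kappa a(x)e^{w(x)}$ and $q(x):=\kappa a(x)e^{-w(x-1)}$. The martingales $M(\cdot,x)$, $x\in\T$, have no common jumps. Each jumps at rate at most $a(x)$, by at most $C\gamma U$, and
\begin{equation}\label{eq:qv}
d\langle M(\cdot,x)\rangle_t=(1+O(\gamma))\,\frac{a(x)}N\,U(t,x)^2\big(1-Q(t,x)\big)\,dt .
\end{equation}
The probability vector $\pi:=mg/N$ is invariant for $\LL$, and $\LL^*$ is the adjoint of $\LL$ in $L^2(\pi)$. The height itself satisfies
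\begin{equation}\label{eq:h}
m(x)\,dh(t,x)=\Big(\tfrac12\nabla\sigma(t,x)+\tfrac1{2\sqrt N}\big(1-Q(t,x)\big)\Big)dt+d\widetilde M(t,x),
\end{equation}
with orthogonal martingales obeying $d\langle\widetilde M(\cdot,x)\rangle_t\le4m(x)dt$.

Put $k:=\cosh w-1$, $\beta:=J/\kappa$ and $E:=(\nu-J\overline m)/\kappa$. Dividing \eqref{eq:gs} by $\kappa a\psi$ gives the \textbf{Riccati equation}
\begin{equation}\label{eq:ric}
\sinh w(x)-\sinh w(x-1)+k(x)+k(x-1)=E-\beta\big(m(x)-\overline m\big).
\end{equation}
The function $w^*$ solves the same equation.

\begin{lemma}\label{lem:basic}
We have $|w|,|w^*|\le\gamma$, $E=2\overline k\ge\theta^2$, and $0\le N\beta\overline m\le1+o(1)$. Under Assumption~\ref{assu}(a), the oscillation of $u$ on an interval $I$ is at most $C(|I|+K_N)/\sqrt N$, and $NJ\asymp\rho(1-\rho)+o(1)$.
\end{lemma}
\begin{proof}
By Perron--Frobenius, $e^{Jt}\Ex e^{-\gamma h(t,\cdot)}$ converges to a positive multiple of $\psi$ as $t\to\infty$. The inequalities $e^{-\gamma}f(x)\le f(x+1)\le e^\gamma f(x)$ survive expectations and limits, so $|w|\le\gamma$. Replacing $n$ by $N-n$ gives $|w^*|\le\gamma$.

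Averaging \eqref{eq:ric} gives $E=2\overline k$. Since $\overline w=\theta$, we get $\theta^2\le E\le2(\cosh\gamma-1)=\nu/\kappa$, which yields the bound on $\beta$. Then \eqref{eq:ric} gives $|\nabla w(x-1)|\le C\gamma^2(1+m(x))$, and the oscillation bound follows.

Finally, let $f(x):=e^{-\theta x}\psi(x)$. Summing \eqref{eq:gs} against $m(x)e^{-\theta x}$ gives $J\,\overline{mf}=(1-\cosh\theta/\cosh\gamma)\overline f$. As $\log f$ is $2\gamma$-Lipschitz, Assumption~\ref{assu}(a) gives $\overline{mf}\asymp\overline f$.
\end{proof}

Let $\omega:=\nabla\chi$ and $\Gamma(x):=p(x)\omega(x)^2+q(x)\omega(x-1)^2$. Differentiating \eqref{eq:gs} once and twice in $\theta$ gives $\LL\chi=v$ and $\LL\partial_\theta\chi+\Gamma=D_N$. Here $\chi(x)-x$ and $\partial_\theta\chi$ are periodic. Since $J$ is even,
\begin{equation}\label{eq:chi}
\LL\chi=v,\qquad\LL^*\chi^*=-v,\qquad D_N=\sum_\T\pi\Gamma=\sum_\T\pi\Gamma^* .
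\end{equation}
The stationary flux $\pi(x)p(x)-\pi(x+1)q(x+1)$ does not depend on $x$. Its sum over $\T$ is $\sum\pi(p-q)=\sum\pi\LL\chi=v$. Therefore
\begin{equation}\label{eq:flux}
v=N\big(\pi(x)p(x)-\pi(x+1)q(x+1)\big)=\kappa g(x)\big(e^{w(x)}-e^{w^*(x)}\big).
\end{equation}
Suppose that $\theta>0$. The function $\psi^*/\psi$ vanishes at $+\infty$, and its increments are given by \eqref{eq:flux}. The function $\kappa\psi(x)\psi(x+1)\omega(x)$ vanishes at $-\infty$ and has increments $vm\psi^2$. Hence
\begin{equation}\label{eq:series}
g(x)=\frac v\kappa\sum_{y\ge x}\frac{\psi(x)^2}{\psi(y)\psi(y+1)},\qquad
\omega(x)=\frac v\kappa\sum_{y\le x}\frac{m(y)\psi(y)^2}{\psi(x)\psi(x+1)} .
\end{equation}
The case $\theta<0$ follows by reflecting $\Z$. For $\theta=0$ we have $v=0$, $g\propto\psi^2$ and $\omega(x)\propto1/(\psi(x)\psi(x+1))$. In all cases $\omega>0$.

\begin{lemma}\label{lem:deloc}
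Under Assumption~\ref{assu}, we have $g,\omega,\omega^*,D_N\asymp1$, $|v|\asymp|\theta|$, and $B_N\asymp\rho(1-\rho)+o(1)$. If $\theta\neq0$, then $\chi(x)$ and $\chi^*(x)$ are both within $C/|\theta|$ of $N\pi((0,x])$, for $0\le x\le N$.
\end{lemma}
\begin{proof}
Since $\overline{mg}=1$, we have $g\asymp1$. The bounds on $\omega$ and $v$ are clear for $\theta=0$, so let $\theta>0$. By \eqref{eq:flux}, $w-w^*\asymp v$. This function has mean $2\theta$, so $w-w^*\asymp v\asymp\theta$. As $\psi^2\asymp\psi/\psi^*$, we obtain
\[
ce^{-C\theta j}\le\psi(x-j)^2/\psi(x)^2\le Ce^{-c\theta j},\qquad j\ge0 .
\]
Now \eqref{eq:series}, Assumption~\ref{assu}(a) and $K_N\theta\to0$ give $\omega\asymp1$. The same holds for $\omega^*$ by symmetry. Thus $\Gamma\asymp a$ and $D_N\asymp1$. Next, $\overline{1-u^2}=1-NE+o(1)=2NJ\overline m+o(1)$, so the bound on $B_N$ follows from Lemma~\ref{lem:basic}.

The function $f(x):=N\pi(x+1)q(x+1)\omega(x)$ is bounded. Multiplying $\LL\chi=v$ by $N\pi$ and using \eqref{eq:flux} gives
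\[
v\big(N\pi(x)-\omega(x)\big)=f(x)-f(x-1).
\]
Summing proves the last claim for $\chi$, and the proof for $\chi^*$ is the same.
\end{proof}

\begin{proof}[Proof of the claim in Example~\ref{ex}]
We have $\beta\overline m\le2(\cosh\gamma-\cosh\theta)=(4\rho(1-\rho)+o(1))\gamma^2$. Hence, for some $c>0$,
\[
e^{w(x)}+e^{-w(x-1)}=\kappa^{-1}-\beta m(x)\ge2\cosh(c\gamma).
\]
So $w$ increases strictly while $|w|<c\gamma$, and it cannot leave $[c\gamma,\gamma]$. By periodicity, $w\ge c\gamma$ everywhere or $w\le-c\gamma$ everywhere. Thus $d_N\to\infty$, and \eqref{eq:series} gives $g\asymp|v|/\gamma$.
\end{proof}

\section{Transition Probability of the Inhomogeneous Walk}\label{sect:walk}

Assumption~\ref{assu} is in force in this section and the next. Let $X_t$ be the walk on $\Z$ generated by $\LL$, and let $P_t(x,y)$ be its transition kernel on $\T$. By \eqref{eq:chi}, $\chi(X_t)-vt$ is a martingale. Its variance is $\mathsf V_t(x):=\Ex_x\int_0^t\Gamma(X_s)ds$.

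\begin{lemma}\label{lem:var}
We have $\mathsf V_t(x)\le C(t+N^{3/2})$.
\end{lemma}
\begin{proof}
Split $\T$ into intervals $I$ with lengths in $[K_N,2K_N]$, and set $f_0:=m|I|/m(I)-1$ on $I$. This function sums to zero on each $I$, and its partial sums are $O(K_N)$. So there is a periodic $f$ with $\nabla f(x)-\nabla f(x-1)=f_0(x)$, $|\nabla f|\le CK_N$ and $|f|\le CN^{3/2}$. Then
\[
m\LL f=\kappa f_0+O(\gamma K_N)\le Cm-\tfrac14 .
\]
Thus $\Gamma\le Ca\le C(C-\LL f)$, and Dynkin's formula finishes the proof.
\end{proof}

For spacetime points $z=(t,x)$ and $z'=(t',x')$, set
\[
d(z,z'):=\frac{|t-t'|^{1/2}}N+\dist_\cT\Big(\frac{\chi(x)+vt}N,\frac{\chi(x')+vt'}N\Big)+N^{-1/4}.
\]
For $t\le t'$, Lemma~\ref{lem:var} gives
\begin{equation}\label{eq:disp}
\Ex_{x'}\dist_\cT\big(\chi(X_{t'-t})/N,\chi(x)/N\big)\le Cd(z,z').
\end{equation}

\begin{proposition}\label{prop:kernel}
For $0\le t\le t'\le\sT$,
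\begin{align}
\frac1N\int_0^t\sum_{y\in\T}a(y)P_s(x,y)^2ds&\le C\big(t^{1/2}N^{-1}+N^{-1/4}\big),\label{eq:k1}\\
\frac1N\int_0^\infty\sum_{y\in\T}a(y)\big(P_{t'-t+s}(x',y)-P_s(x,y)\big)^2ds&\le Cd(z,z').\label{eq:k2}
\end{align}
\end{proposition}
\begin{proof}
Let $\Phi$ be the $N$-periodic function equal to $y-y^2/N$ on $[0,N]$. It is even, and $0\le\Phi\le\dist(\cdot,N\Z)$. Take independent walks $X,X'$ started from $x,x'$, and consider the martingale $\Delta_t:=\chi(X_t)-\chi(X_t')$.

The walks are nearest-neighbor, so $\Delta$ cannot jump over a multiple of $N$. Between such multiples $\Phi$ is quadratic. The drift of $\Phi(\Delta)$ is therefore $-(\Gamma(X)+\Gamma(X'))/N$, plus $2\alpha(X)$ when $X=X'$ in $\T$. Here $\alpha(y):=p(y)\omega(y)+q(y)\omega(y-1)\asymp a(y)$. Hence
\begin{equation}\label{eq:tanaka}
2\int_0^t\sum_{y\in\T}\alpha(y)P_s(x,y)P_s(x',y)\,ds=\Ex\Phi(\Delta_t)-\Phi(\Delta_0)+\frac{\mathsf V_t(x)+\mathsf V_t(x')}N .
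\end{equation}
For $x=x'$ the right side is at most $2\mathsf V_t^{1/2}+2\mathsf V_t/N$, which proves \eqref{eq:k1}.

Now let $\eta$ be a signed measure on $\T$ of total mass zero, and integrate \eqref{eq:tanaka} against $\eta\otimes\eta$. The terms containing $\mathsf V$ drop out. Since $\eta P_t\to0$ as $t\to\infty$,
\[
2\int_0^\infty\sum_y\alpha(y)(\eta P_s)(y)^2ds=-\sum_{y,y'}\eta(y)\eta(y')\Phi\big(\chi(y)-\chi(y')\big).
\]
For $\eta=P_{t'-t}(x',\cdot)-\delta_x$, the right side is at most $2\Ex_{x'}\Phi(\chi(X_{t'-t})-\chi(x))$. So \eqref{eq:k2} follows from \eqref{eq:disp}.
\end{proof}

\section{Moment Bounds and Tightness}\label{sect:tight}

\begin{proposition}\label{prop:tight}
Suppose that $\cU_N(0,\cdot)$ converges in $C(\cT)$. Then $\sup_{t\le\sT,x}\Ex U(t,x)^j\le C(j,T)$ for every $j\geq2$. Moreover, $\cU_N$ is tight and its limit points are continuous.
\end{proposition}
\begin{proof}
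Write $\|\cdot\|_j$ for the norm of $L^j(\Pr)$. The Burkholder--Rosenthal inequality bounds the $j$-th moment of a martingale $Y$ started at zero by $C(j)\Ex[\langle Y\rangle^{j/2}+\sum|\text{jumps of }Y|^j]$. Let $f$ be deterministic with $|f|\le2$, and set $\mathsf q:=\frac1N\int\sum_ya(y)f(s,y)^2ds$. For $\int\sum_yf\,dM$, the two terms are at most $C\mathsf q^{j/2}\sup\Ex U^j$ and $C\gamma^{j-2}\mathsf q\sup\Ex U^j$. Thus
\begin{equation}\label{eq:bdg}
\Big\|\int\sum_yf(s,y)\,dM(s,y)\Big\|_j\le C(\mathsf q^{1/2}+\gamma)\sup_{s,y}\|U(s,y)\|_j,
\end{equation}
where the supremum is over the times of integration. It is finite for each $N$.

Duhamel's formula for \eqref{eq:Lang} reads
\[
U(t,x)=(P_tU(0,\cdot))(x)+I(t,x),\qquad I(t,x):=\int_0^t\sum_yP_{t-s}(x,y)\,dM(s,y).
\]
By \eqref{eq:k1} and \eqref{eq:bdg}, there is $t_0>0$ such that $\sup_x\|U(t,x)\|_j$ at most doubles over any time interval of length $t_0N^2$. This proves the moment bound.

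For the first term in Duhamel's formula, let $\varpi$ be a common concave modulus of continuity of the functions $\cU_N(0,\cdot)$. Run two walks independently until they meet, and together afterwards. Their order is preserved, so $\Ex|\chi(X_t)-\chi(X'_t)|$ is constant. By Jensen's inequality, $P_tU(0,\cdot)$ has modulus $\varpi$ in the coordinate $\chi/N$. With the Markov property and \eqref{eq:disp}, this shows that the first term changes by at most $\varpi(Cd(z,z'))$ between $z$ and $z'$.

For the second term, Proposition~\ref{prop:kernel} and \eqref{eq:bdg} give $\|I(z)-I(z')\|_{32}\le Cd(z,z')^{1/2}$. Apply chaining to the $O(N^3)$ points with integer time. For $2^{-i}\ge N^{-1/4}$, they admit nets of $d$-mesh $C2^{-i}$ and cardinality $C8^i$. The links at level $i$ contribute $C8^{i/32}2^{-i/2}$ in $L^{32}$, which is summable. The step from the finest net to all points contributes $CN^{3/32-1/8}\to0$. So $U$ is bounded and asymptotically $d$-equicontinuous, in probability, at integer times.

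It remains to treat the other times. Every $x$ is within distance $K_N$ of some $x'$ with $m(x')\ge c$, and $|\log U(t,x)-\log U(t,x')|\le2\gamma K_N\to0$. With probability tending to one, no such bond $x'$ carries more than $\log N$ jumps in any interval $[i,i+1]$, $i\le\sT$. Hence $U(t,x)/U(\lfloor t\rfloor,x)\to1$ uniformly, in probability.
\end{proof}

\section{Proof of Theorems~\ref{thm:away} and~\ref{thm:half}}\label{sect:main}

\subsection{Martingale problem}\label{sect:mp}
We first specify the meaning of \eqref{eq:spde}. Let $(\lambda,\Psi)$ be the principal Floquet pair of $\frac12\partial_{yy}+\cV$. Thus $\Psi\in H^1_{\rm loc}$ is positive, $\Psi(0)=1$, $\Psi(y+1)=e^\vartheta\Psi(y)$, and $\frac12\Psi''+\cV\Psi=\lambda\Psi$. Let $\Psi^*$ correspond to $-\vartheta$, scaled so that $G:=\Psi\Psi^*$ has integral one over $\cT$. The operator
\[
\cL f:=\tfrac12\Psi^{-2}(\Psi^2f')'
\]
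generates a diffusion on $\cT$ with invariant density $G$ and adjoint $\cL^*$. The pair $(\lambda,\Psi)$ is unique, because the ratio of two candidates is a positive eigenfunction of $\cL$ and hence is constant.

The semigroup of $\frac12\partial_{yy}+\cV$ is $e^{\lambda t}\Psi e^{t\cL}\Psi^{-1}$. For $\vartheta=0$ this is the ground state representation of the operator defined by quadratic forms, which is the one used in \cite{CT}. So $\cZ$ is a mild solution of \eqref{eq:spde} exactly when $\cU:=e^{-\lambda t}\cZ/\Psi$ is a mild solution of
\begin{equation}\label{eq:gen}
\partial_t\cU=\cL\cU+\sqrt B\,\xi\,\cU
\end{equation}
with $B=1$. Equation \eqref{eq:she} also has this form, with $\cL=\cL^*=\frac D2\partial_{yy}$ and $G=1$. In both cases Nash's inequality bounds the kernel of $e^{t\cL}$ by $C(1+t^{-1/2})$. Picard iteration then gives a unique mild solution with locally bounded second moments \cite{W}.

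We use the standard characterization of this solution; see \cite{KS,W} and \cite[Proposition 4.11]{BG}. Let $\cU$ be continuous with locally bounded moments. Suppose that, for every $\phi$ in a core of $\cL^*$,
\begin{equation}\label{eq:mp}
\int_\cT\phi\,\cU G\Big|_0^t-\int_0^t\!\int_\cT(\cL^*\phi)\,\cU G\quad\text{is a martingale with bracket}\quad B\int_0^t\!\int_\cT\phi^2\cU^2G^2 .
\end{equation}
Then $\cU$ has the law of the mild solution of \eqref{eq:gen}.

On the microscopic side, for any deterministic $\phi_N(t,x)$ that is smooth in $t$,
\begin{equation}\label{eq:dmp}
\sum_\T\pi\phi_NU\Big|_0^{N^2t}-\int_0^{N^2t}\sum_\T\pi U\,(\partial_s+\LL^*)\phi_N\,ds
\end{equation}
is a martingale. By \eqref{eq:qv}, its bracket is
\begin{equation}\label{eq:dqv}
\frac{1+O(\gamma)}{N^2}\int_0^{N^2t}\overline{mg^2\phi_N^2U^2(1-Q)}\,ds .
\end{equation}
For bounded $\phi_N$, these martingales and their brackets have bounded moments of all orders, by Proposition~\ref{prop:tight} and \eqref{eq:bdg}. It therefore suffices to identify the limits of \eqref{eq:dmp} and \eqref{eq:dqv}.

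\subsection{Self-averaging}
Here we replace $Q$ by $u^2$ in \eqref{eq:dqv}. Let $\mathsf f_t$ be the law of $\sigma(t,\cdot)$, and put $\mathsf f:=\sT^{-1}\int_0^\sT\mathsf f_tdt$. Write $\sigma^x$ for $\sigma$ with the sites $x$ and $x+1$ exchanged, and set $\varepsilon_x:=\sum_\sigma|\mathsf f(\sigma)-\mathsf f(\sigma^x)|$.

\begin{lemma}\label{lem:ent}
If $\overline m\asymp1$, then $\sum_{x\in\T}\varepsilon_x\le C\sqrt N$.
\end{lemma}
\begin{proof}
In this proof, $\sum'$ runs over configurations with $\sigma(x)=-1$ and $\sigma(x+1)=1$. For these, set $j_+:=\ell a(x)\mathsf f_t(\sigma)$ and $j_-:=ra(x)\mathsf f_t(\sigma^x)$. Let
\[
\mathcal E_x(t):={\sum}'(j_+-j_-)\log(j_+/j_-)\ge0,\qquad S(t):=\sum_\sigma\mathsf f_t\log\mathsf f_t\in[-N\log2,0].
\]
We have $\frac d{dt}\Ex h(t,x)=2\sum'(j_+-j_-)$, so the forward equation gives $S'=-\sum_x\mathcal E_x+\gamma\sum_x\frac d{dt}\Ex h(t,x)$. With $H(x):=\Ex h(\sT,x)-h(0,x)$, it follows that
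\[
\int_0^\sT\sum_x\mathcal E_x\,dt\le N\log2+\gamma\sum_xH(x).
\]
Summing \eqref{eq:h} over $\T$ gives $\sum mH\le\sqrt N\,\sT$. Also $|H(x)-H(y)|\le2N$ for all $x,y$. Hence $H\le C\sT/\sqrt N$, and $\int_0^\sT\sum_x\mathcal E_x\,dt\le C\sT$.

Since $(j_+-j_-)^2\le(j_++j_-)(j_+-j_-)\log(j_+/j_-)$ and $\sum'(j_++j_-)\le a(x)$, the Cauchy--Schwarz inequality gives $\sum'|j_+-j_-|\le(a(x)\mathcal E_x)^{1/2}$. Therefore
\[
\sum_\sigma|\mathsf f_t(\sigma)-\mathsf f_t(\sigma^x)|\le4\big(m(x)\mathcal E_x(t)\big)^{1/2}+2N^{-1/2}.
\]
Average over $t$, sum over $x$, and apply Cauchy--Schwarz again.
\end{proof}

\begin{proposition}\label{prop:avg}
In the setting of Proposition~\ref{prop:tight}, let $\phi_N$ be uniformly bounded. Suppose that its oscillation on spatial intervals of length $\sqrt N$ tends to zero uniformly. Then
\[
\frac1{N^2}\int_0^\sT\Big|\overline{mg^2\phi_N^2U^2(Q-u^2)}\Big|\,ds\longrightarrow0\quad\text{in probability.}
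\]
\end{proposition}
\begin{proof}
Fix a small $\delta>0$, and split $\T$ into intervals $I$ with lengths in $[\delta\sqrt N,2\delta\sqrt N]$. Let $I^+$ be $I$ together with the next site, and let $\sigma_I$ be the average of $\sigma$ over $I^+$. By Proposition~\ref{prop:tight}, $\phi_N^2U^2$ is bounded and asymptotically constant on each $I$, in probability. So we may compare $Q$ with $\sigma_I^2$, and then $\sigma_I^2$ with $u^2$.

For the first comparison, set
\[
V_I:=\frac1{|I|}\sum_{x\in I}m(x)g(x)^2\big(\sigma(x)\sigma(x+1)-\sigma_I^2\big).
\]
Expand $\Ex_{\mathsf f}V_I^2$ as a sum over pairs $x,y\in I$. Pairs with $|x-y|\le1$ contribute $o(1)$, since $\max m\le CK_N$. For any other pair, the four sites $x,x+1,y,y+1$ can be sent to any four distinct sites of $I^+$ by at most four transpositions. Each transposition is a product of adjacent ones that uses every bond of $I$ at most twice. By the triangle inequality, the resulting permutation changes $\mathsf f$ by at most $8\sum_{x\in I}\varepsilon_x$ in $\ell^1$. It leaves $\sigma_I$ unchanged.

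Now average over the four target sites $x_1,\dots,x_4$. The average of $(\sigma(x_1)\sigma(x_2)-\sigma_I^2)(\sigma(x_3)\sigma(x_4)-\sigma_I^2)$ is $O(1/|I|)$, because it would be zero if repeated sites were allowed. We conclude that
\[
\Ex_{\mathsf f}V_I^2\le C\sum_{x\in I}\varepsilon_x+o(1).
\]
By Lemma~\ref{lem:ent}, the average of $\Ex_{\mathsf f}|V_I|$ over all intervals is at most $C\sqrt\delta+o(1)$.

For the second comparison, write $I^+=(x_1,x_2]$. By \eqref{eq:U} and Lemma~\ref{lem:basic}, for $x\in I$,
\[
\log\frac{U(s,x_2)}{U(s,x_1)}=-\gamma|I^+|\big(\sigma_I+u(x)+O(\delta)\big).
\]
Hence $U(s,x)|\sigma_I+u(x)|\le C\delta U(s,x)+C\delta^{-1}|U(s,x_2)-U(s,x_1)|$. The last term tends to zero uniformly in probability. Let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:away}(a)}
The bounds on $D_N$ and $B_N$ are in Lemma~\ref{lem:deloc}. That lemma also gives $N|v|\to\infty$ and $\chi^*-\chi=o(N)$, and it shows that the image of $\pi$ under $\chi/N$ converges to Lebesgue measure. Pass to a subsequence along which $\cU_N\Rightarrow\cU$.

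For $\phi\in C^\infty(\cT)$, take $\phi_N(s,x):=\phi((\chi^*(x)+vs)/N)$. By \eqref{eq:chi} and Taylor's formula,
\[
(\partial_s+\LL^*)\phi_N=\frac{\Gamma^*(x)}{2N^2}\,\phi''\Big(\frac{\chi^*(x)+vs}N\Big)+O\big(a(x)N^{-3}\big).
\]
The error is negligible in \eqref{eq:dmp} because $\sum\pi a\le C$. The first term of \eqref{eq:dmp} converges to $\int_\cT\phi\,\cU|_0^t$.

For the remaining terms, let $b_N(x)\ge0$ be weights with $\sum_\T b_N\to b$. Uniformly over $t\le T$ and over $F$ in a compact subset of $C([0,T]\times\cT)$,
\begin{equation}\label{eq:rot}
\int_0^t\sum_{x\in\T}b_N(x)F\big(s,\chi(x)/N+Nvs\big)\,ds\longrightarrow b\int_0^t\!\int_\cT F .
\end{equation}
Indeed, for each fixed $x$, the second argument goes around $\cT$ at constant speed in time $1/(N|v|)\to0$. With $b_N=\pi\Gamma^*$, the integral in \eqref{eq:dmp} converges to $\frac D2\int_0^t\int_\cT\phi''\cU$. With Proposition~\ref{prop:avg} and $b_N=mg^2(1-u^2)/N$, the bracket \eqref{eq:dqv} converges to $B\int_0^t\int_\cT\phi^2\cU^2$. This is \eqref{eq:mp}. \qed

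\subsection{Proof of Theorem~\ref{thm:away}(b)}
Suppose that, along a subsequence, the supremum in \eqref{eq:nottight} is at most a fixed $R$ on events $\Omega_N$ of probability at least $p_0>0$. Put $Y(t):=e^{c_Nt}\sum_\T\pi U(t,\cdot)$. Since $e^{-c_Nt}Y$ is a positive martingale, $p_0e^{-R-c_N\sT}\le e^R$. So $c_N\ge-C/N^2$.

Stop $Y$ at time $\sT$, or earlier if $\max_x|\log U+c_Nt|$ exceeds $R$. The stopped process is bounded. Its drift $c_NY$ has constant sign, so the expected total drift is bounded too. It\^o's formula for $Y^2$ then bounds the expected bracket of the stopped process. By \eqref{eq:qv} and $m\ge c$,
\begin{equation}\label{eq:upper}
\Ex\Big[\mathbf 1_{\Omega_N}\frac1{N^3}\int_0^\sT\sum_\T g^2(1-Q)\,dt\Big]\le C .
\end{equation}

On the other hand, $J\ge c/N$ by Lemma~\ref{lem:basic}. So on $\Omega_N$ we have $h(\sT,x)-h(0,x)\ge cN^{3/2}$ for all $x$. Split $\T$ into intervals with lengths in $[S\sqrt N,2S\sqrt N]$, and let $F:=\min_Ig^2$ on each interval $I$. Then $e^{-CS}g^2\le F\le g^2$, because $\log g$ is $2\gamma$-Lipschitz.

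Sum \eqref{eq:h} against $F$ and integrate over $[0,\sT]$. On $\Omega_N$, the left side is at least $c_1N^{3/2}\sum F$, with $c_1$ independent of $S$. The gradient term telescopes on each interval and is at most $TS^{-1}N^{3/2}\sum F$. The martingale has variance at most $4\sT\max m\,(\sum F)^2=o(N^3)(\sum F)^2$. Fix $S$ large. Then
\[
\int_0^\sT\sum_\T F(1-Q)\,dt\ge c_1N^2\sum_\T F
\]
on a subset of $\Omega_N$ of probability at least $p_0/2$. The left side of \eqref{eq:upper} is thus at least $c\,\overline{g^2}$, which diverges. This is a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm:half}}
We first check \eqref{eq:H}. The jumps of $A_N$ are at least $-1$. If $|A_N|=R$ at some site, then $|A_N|\ge R/2$ on about $\min(R/2,N)$ adjacent sites. The $L^2$ bound therefore gives $\max|A_N|\le CN^{1/3}$, which implies \eqref{eq:H}.

Next we bound $E$. Let $f$ be the multiple of $e^{-\theta x}\psi(x)$ with $\overline{f^2}=1$, and put $\mathsf x:=N(\overline{(\nabla f)^2})^{1/2}$. Equation \eqref{eq:gs} gives
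\[
E=2(\cosh\theta-1)-\cosh\theta\;\overline{(\nabla f)^2}+\beta\,\overline{(m-\overline m)f^2}.
\]
Sum the last term by parts, and use $\max f^2\le1+2\mathsf x$. This yields
\[
N^2E\le C-\mathsf x^2+C\|A_N\|_{L^2}\,\mathsf x(1+2\mathsf x)^{1/2}\le C .
\]
In particular, $N\beta\to1$ and $\overline{u^2}\to0$.

Let $Y_N(y):=N\sinh w(\lfloor Ny\rfloor)$. This is bounded in $L^2(\cT)$, since $E=2\overline k$. By \eqref{eq:ric}, the total variation of $Y_N+2N\beta A_N$ is at most $2N^2E$. Along a subsequence, this sum therefore converges strongly in $L^2$, while $Y_N\to Y$ weakly and $N^2E\to2\lambda$. It follows that $Y_N^2dy\to Y^2dy+4\mu$. In the limit, \eqref{eq:ric} becomes
\[
Y'+Y^2+4\mu+2A'=2\lambda .
\]
Thus $\psi(Ny)$ converges uniformly on $[0,1]$ to $\Psi(y):=\exp\int_0^yY$, and $(\lambda,\Psi)$ is the principal pair for $\cV=A'+2\mu$. By uniqueness, the whole sequence converges. The same argument applies to $\psi^*$, so $g(Ny)\to G(y)$ uniformly.

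Assumption~\ref{assu} now holds, and $v=O(1/N)$. By Proposition~\ref{prop:tight} and $\omega\asymp1$, the process $U(N^2t,Ny)$ is tight with continuous limit points. (The proof of that proposition uses only boundedness and equicontinuity of the initial data.) Moreover,
\[
Z_N(t,y)=e^{N^2\kappa Et/\overline m}\,\psi(Ny)\,U(N^2t,Ny)
\]
at lattice points, and $N^2\kappa E/\overline m\to\lambda$. It remains to verify \eqref{eq:mp}.

Take $\phi\in C^1(\cT)$ with $f:=\cL^*\phi$ continuous. Since $\int fG=0$, the function $f_N:=f(\cdot/N)-\sum\pi f(\cdot/N)$ converges uniformly to $f$. Let $\phi_N$ be the periodic solution of $N^2\LL^*\phi_N=f_N$ with $\phi_N(0)=\phi(0)$. The function $N\kappa\psi^*(x)\psi^*(x+1)\nabla\phi_N(x)$ has increments $m(\psi^*)^2f_N/N$, and it takes both signs or vanishes somewhere in each period. So it is bounded on $[0,N]$. By \eqref{eq:H}, every limit point of $\phi_N(N\cdot)$ solves $\cL^*\widetilde\phi=f$, and hence equals $\phi$.

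Use $\phi_N$ in \eqref{eq:dmp} and \eqref{eq:dqv}. By \eqref{eq:H}, Proposition~\ref{prop:avg} and $\overline{mu^2}\to0$, we obtain \eqref{eq:mp} with $B=1$. The last limit follows from $\overline{u^2}\to0$ and the oscillation bound in Lemma~\ref{lem:basic}.

For the final assertion, note that $\mu=0$ exactly when $A_N\to A$ strongly. Let $(\lambda_0,\Psi_0)$ be the principal pair for the potential $A'$. Then
\[
(\lambda-\lambda_0)\int_\cT\Psi\Psi_0^*\,dy=2\int_\cT\Psi\Psi_0^*\,d\mu ,
\]
which is positive if $\mu\ne0$. For $\cZ^\ic\not\equiv0$, the number $\lambda$ is the exponential growth rate of $\Ex\int_0^1\cZ(t,y)dy$. So the two solutions have different laws. \qed

\section{Proof of Theorem~\ref{thm:iid}}\label{sect:iid}

\subsection{Local limits of the Riccati equation}
Assume \eqref{eq:H}. For a length $L\to\infty$, define
\[
W_x(s):=\beta L\sum_{x<z\le x+Ls}\big(m(z)-\overline m\big),\qquad y_x(s):=Lw(x+\lfloor Ls\rfloor),\qquad s\in\R,
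\]
with the usual sign convention for $s<0$. Functions of $s$ are said to converge if they do so locally uniformly.

\begin{lemma}\label{lem:loc}
Suppose that $EL^2\le1$ and that $\sup_x\sup_{|s|\le1}|W_x(s)|$ is bounded. Then $L\max|w|$ is bounded. If $EL^2\to e$ and $W_{x_N}$ converges to a continuous $W$, then along a subsequence $y_{x_N}$ converges to a bounded solution of
\begin{equation}\label{eq:ode}
y'=e-y^2-W'\qquad\text{on }\R .
\end{equation}
The same statements hold for $w^*$.
\end{lemma}
\begin{proof}
Put $Y:=L\sinh w$. We have $Y=(1+o(1))Lw$ and $2L^2k=(1+o(1))Y^2$. Suppose that $R:=\max|Y|$ is large and $Y(x)=R$. Summing \eqref{eq:ric} backward from $x$, and using $k\ge0$, gives $Y\ge R-C$ on $[x-L,x]$. Summing again with this bound gives $Y(x-\lfloor L\rfloor)\ge R+c(R-C)^2-C$. Hence $R\le C$. If $Y(x)=-R$, sum forward instead.

By \eqref{eq:ric}, $y_x+W_x$ is now uniformly Lipschitz up to $o(1)$. So we may pass to the limit in the summed equation.
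\end{proof}

For $E>0$, take $L:=E^{-1/2}$. We say that the environment has \textbf{level} $\varrho$ if the following two conditions hold.
\begin{enumerate}[label=\roman*)]
\item For any $x_N$, every subsequence of $W_{x_N}$ has a further subsequence converging to an absolutely continuous $W$ with $\int_\R(W')^2\le\frac{16}3\varrho$.
\item There are sets $\mathcal G_N\subset\T$ with $|\mathcal G_N|/N\to1$ such that $W_{x_N}\to0$ whenever $x_N\in\mathcal G_N$.
\end{enumerate}

\begin{proposition}\label{prop:super}
If $d_N\to\infty$ and the environment has level $\varrho<1$, then the homogeneous limit holds.
\end{proposition}
\begin{proof}
Every local limit $y$ is a bounded solution of \eqref{eq:ode} with $e=1$. On any interval,
\begin{equation}\label{eq:square}
\int(W')^2=\int\big((1-y^2)^2+(y')^2\big)-2\big[y-\tfrac13y^3\big]=\int(1-y^2+y')^2-4\big[y-\tfrac13y^3\big],
\end{equation}
where the brackets denote increments over the interval. The first equality gives $\int_\R(1-y^2)^2\le C$. Choose $b\in(0,1)$ with $8(b-b^3/3)>\frac{16}3\varrho$.

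We claim that, for large $N$, the function $Lw$ cannot take both a value $\ge b$ and a value $\le-b$. If it did, then by periodicity it would cross $(-b,b)$ downward on some interval. Take a local limit at the left end of this interval. If the rescaled length stays bounded, the second equality in \eqref{eq:square} gives $\int(W')^2\ge8(b-b^3/3)$, which is too large. Otherwise $|y|\le b$ on $[0,\infty)$, which contradicts $\int(1-y^2)^2\le C$.

After a reflection, we may thus assume that $Lw>-b$ everywhere. Every local limit then satisfies $\int_\R(1-y)^2\le C$. By compactness, there is a fixed $S$ such that $Lw$ has average at least $\frac12$ on every interval of length $SL$. Consequently
\[
ce^{c(x'-x)/L}\le\psi(x')/\psi(x)\le e^{C(x'-x)/L},\qquad x\le x' .
\]
So $\theta>0$, and \eqref{eq:series} gives $g\asymp vL$. This is Assumption~\ref{assu}(b).

For $x_N\in\mathcal G_N$, the local limit is a bounded solution of $y'=1-y^2$ on $\R$ with $y\ge-b$. The bounded solutions are $\pm1$ and the translates of $\tanh$, so $y\equiv1$. Hence $L\theta=L\overline w\to1$. By \eqref{eq:series}, \eqref{eq:H} and dominated convergence, both $g$ and $\omega$ are asymptotic to $vL/(2\kappa)$ on $\mathcal G_N$. They are bounded and $\overline\omega=1$, so both converge to $1$ in measure. This gives $D_N\to1$ and $\chi(x)=x+o(N)$.

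Finally, $NE=N\theta^2+o(1)\to(1-2\rho)^2$. Thus $2NJ$ and $\overline{1-u^2}$ both tend to $4\rho(1-\rho)$. So does $B_N$, by \eqref{eq:H} and the slow variation of $g$ and $u$.
\end{proof}

\begin{proposition}\label{prop:sub}
If the environment has some finite level and $\limsup L|\theta|<1$, then $\overline{g^2}\to\infty$.
\end{proposition}
\begin{proof}
Suppose that $\overline{g^2}$ is bounded along a subsequence. Choose $x\in\T$ uniformly at random, and consider $(y_x,y_x^*,g(x+\lfloor L\cdot\rfloor))$. We have $\overline g\asymp1$ and $\nabla\log g=w+w^*$. By Lemma~\ref{lem:loc}, this triple converges in law, along a further subsequence, to a stationary process $(y,y^*,\mathsf g)$.

Both $y$ and $y^*$ are bounded solutions of $y'=1-y^2$, and so are nondecreasing. By stationarity, each is constant in $s$, with value $\pm1$. Since $\mathsf g(s)=\mathsf g(0)e^{(y+y^*)s}$, stationarity also forces $y^*=-y$ on the event $\{\mathsf g>0\}$. This event has positive probability, by uniform integrability of $g$.

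By \eqref{eq:flux}, $\mathsf g\cdot(y-y^*)=\lim Lv/\kappa$ is deterministic. We have just seen that it is nonzero with positive probability. Hence $y=-y^*$ almost surely, with a deterministic sign. Then $L|\theta|=|L\overline w|\to1$, a contradiction.
\end{proof}

\subsection{Proof of part (a)}
If $\rho\ne\frac12$, then $L\le1/|\theta|\le C\sqrt N$. By \eqref{eq:H}, $W_x\to0$ uniformly in $x$. So the level is $0$, and Proposition~\ref{prop:super} applies.

Now let $m$ be i.i.d.\ with $t^2\Pr[m>t]\to0$. With probability tending to one, $m$ agrees on $\T$ with $\widehat m:=m\mathbf 1_{\{m\le\sqrt N\}}$. We have $\Ex\widehat m\to1$, $\Ex\widehat m^2=O(\log N)$ and $\Ex\widehat m^4=o(N)$. Consider the centered partial sums in a window of length $2\sqrt N$. By Doob's $L^4$ inequality, they exceed $\delta\sqrt N$ in absolute value with probability at most
\[
C\delta^{-4}N^{-2}\big(N\log^2N+o(N^{3/2})\big)=o(N^{-1/2}).
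\]
A union bound over $O(\sqrt N)$ windows proves \eqref{eq:H} in probability.

Conversely, \eqref{eq:gs} and $|w|\le\gamma$ give $Jm(x)\le1-2\kappa e^{-\gamma}=N^{-1/2}$ for all $x$. Suppose that $t_i^2\Pr[m>t_i]\ge c$ for some $t_i\to\infty$. Fix $S$ and take $N=\lfloor t_i^2/S^2\rfloor$. With probability bounded away from zero, $\max m>S\sqrt N$, and then $2NJ\le2/S$. For large $S$ this rules out $2NJ\to4\rho(1-\rho)$. \qed

\subsection{Proof of part (b)}
Condition \eqref{eq:H} holds in probability, as in part (a). If $\Lambda$ is bounded, then $\max_{|I|\le N}|m(I)-\overline m|I||$ is tight. Also $\beta L\le C/d_N\to0$. So the level is $0$, and Proposition~\ref{prop:super} applies.

Let $\Lambda\to\infty$, and put $L_c:=N/d_c$. Note that $\sqrt N\ll L_c\ll N$. Define
\[
\widetilde W_x(s):=\frac{L_c}N\sum_{x<z\le x+L_cs}\big(m(z)-\overline m\big).
\]
On compact sets, replacing $\overline m$ by $1$ causes an error of order $\sqrt\Lambda/d_c^2\to0$ in probability. After this replacement,
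\[
\widetilde W_x(s)=\frac1{b\sqrt{L_c}}\sum_{x<z\le x+L_cs}\zeta(z),\qquad b^2=\frac{d_c^3}\Lambda=\frac18\log\Lambda .
\]
We use Mogul'skii's moderate deviation theorem \cite{M}. For bounded i.i.d.\ variables of mean zero and variance one, and $1\ll b\ll\sqrt{L_c}$, such paths satisfy a large deviation principle in the uniform norm on $[-S,S]$. The speed is $b^2$, and the good rate function is $\frac12\int(W')^2$.

The number of windows of length $L_c$ in $\T$ is $d_c=\exp((\frac83+o(1))b^2)$. So for fixed $S$ and $\delta>0$, the following hold with probability tending to one.
\begin{enumerate}[label=\roman*)]
\item For each $x$ in a grid of spacing $\lfloor L_c\rfloor$, $\widetilde W_x$ is within $\delta$ of the compact set $\{\int_{-S}^S(W')^2\le\frac{16}3\}$. This is a union bound.
\item For all but a fraction $\delta$ of the sites, $\widetilde W_x$ is within $\delta$ of zero. This follows from $b\to\infty$ and Markov's inequality.
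\item For some $x$, $\widetilde W_x$ is within $\delta$ of $2\tanh$. This follows from the independence of disjoint windows, because $\int_{-S}^S(2\sech^2)^2<\int_\R(2\sech^2)^2=\frac{16}3$.
\end{enumerate}
Pass to a subsequence along which these hold almost surely for all $S$ and $\delta$, for large $N$. We have
\[
W_x(s)=N\beta\,\frac L{L_c}\,\widetilde W_x\Big(\frac L{L_c}s\Big),\qquad\limsup N\beta\le1 .
\]
By i) and ii), the environment has level $\limsup(L/L_c)^3$ whenever this number is finite.

If $\liminf d_N/d_c>1$, then $L\le1/|\theta|$ gives $\limsup L/L_c<1$. Proposition~\ref{prop:super} yields the homogeneous limit.

Suppose instead that $\limsup d_N/d_c<1$, so that $\rho=\frac12$. We claim that $\liminf EL_c^2\ge1$. Otherwise $EL_c^2\to e<1$ along a subsequence, and then $N\beta\to1$. By iii) and Lemma~\ref{lem:loc}, applied with the length $L_c$, there is a bounded solution of $y'=e-y^2-2\sech^2$. Multiply by $\varphi^2$, where $\varphi:=\sech$, and integrate by parts. Since $\varphi''+2\varphi^3=\varphi$, we get
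\[
e\int\varphi^2=\int(y\varphi-\varphi')^2+\int\big(2\varphi^4-(\varphi')^2\big)\ge\int\varphi^2 .
\]
This contradicts $e<1$ and proves the claim.

Hence $\limsup L/L_c\le1$. The level is therefore finite, and $\limsup L|\theta|\le\limsup d_N/d_c<1$. Proposition~\ref{prop:sub} gives $\overline{g^2}\to\infty$, and Theorem~\ref{thm:away}(b) gives \eqref{eq:nottight}. \qed

\end{document}
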